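\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Palais-Smale sequences of Liouville type problems]{Palais-Smale sequences of Liouville type problems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of approximate solutions to the problem
\begin{equation*}
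Pu+Q=\rho\,\frac{h e^{nu}}{\int_M h e^{nu}\,dV}\quad\mbox{on }M,\tag{$\mathcal L_\rho$}
\end{equation*}
where $M$ is a closed manifold of dimension $n\geq2$, $P$ has principal part $(-\Delta)^{n/2}$ and only constants in its kernel, and $h$ may have conical singularities. We quantize their concentration masses and prove the Palais-Smale condition for $\rho$ outside an explicit discrete set. In particular the $Q$-curvature functional satisfies this condition exactly when the total $Q$-curvature is not a positive integer multiple of that of the sphere. We also prove the Palais-Smale condition for nonresonant Toda systems of every Lie type.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$, with distance $d$. We study the Liouville type problem
\begin{equation}\label{problem}
Pu+Q=\rho\,\frac{h e^{nu}}{\int_M h e^{nu}\,dV}\quad\mbox{on }M,\qquad \rho:=\int_MQ\,dV.
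\end{equation}
Here $Q\in C^0(M)$, and $P$ is a real self-adjoint differential, or classical pseudodifferential, operator with principal symbol $|\xi|_g^n$ whose kernel consists of the constants. It may have negative eigenvalues. The weight is
\[
h(x)=h_0(x)\prod_{j=1}^N d(x,p_j)^{n\alpha_j},\qquad 0<h_0\in C^0(M),\quad \alpha_j>-1,
\]
where $p_1,\ldots,p_N$ are distinct points and $N=0$ is allowed. When $P$ is the Paneitz operator, or the critical GJMS operator, $Q$ is the $Q$-curvature and $h\equiv1$, the solutions give conformal metrics $e^{2u}g$ of constant $Q$-curvature. When $n=2$, $P=-\Delta$ and $N\geq1$, \eqref{problem} is the singular Liouville equation.

Solutions with zero mean are the critical points of
\[
J(u)=\frac12\langle Pu,u\rangle+\int_MQu\,dV-\frac\rho n\log\int_Mhe^{nu}\,dV
\]
on $\cH:=\{u\in H^{n/2}(M):\int_Mu\,dV=0\}$. Our purpose is to decide whether $J$ satisfies the \emph{Palais-Smale condition}, that is, whether a sequence $(u_k)\subset\cH$ with $J(u_k)$ bounded and
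\begin{equation}\label{PS}
J'(u_k)\to0\quad\mbox{in }\cH^*
\end{equation}
must have a convergent subsequence. With $\N=\{1,2,\ldots\}$ and $\N_0=\N\cup\{0\}$, we set
\[
\Lambda:=(n-1)!\,|S^n|,\qquad
\Gamma:=\Big\{\Lambda\Big(\ell+\sum_{j\in I}(1+\alpha_j)\Big):\ \ell\in\N_0,\ I\subset\{1,\ldots,N\}\Big\}\setminus\{0\}.
\]
For $n=2$ one has $\Lambda=4\pi$, which becomes the usual $8\pi$ if the nonlinearity is written as $e^u$.

We first recall what is known. On surfaces, exact solutions form a compact set when $\rho\notin\Gamma$. This comes from the work of Brezis and Merle (\cite{BM}) and Li and Shafrir (\cite{LS}) if $N=0$, and from \cite{BT,BMo} in the singular case. For the $Q$-curvature equation the corresponding result was proved in \cite{DR,Mal} when $n=4$ and in \cite{Mar,Nd} in higher dimension; see \cite{JSY} for conical singularities. The existence theorem of Djadli and Malchiodi (\cite{DM}), and later ones such as \cite{BDM,JSY,Nd}, combine this compactness with Struwe's monotonicity trick (\cite{St}), because the Palais-Smale condition was not available.

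For the regular equation in dimension two, Palais-Smale sequences were treated under additional assumptions in \cite{OS} and \cite{Mz}. Recently Malchiodi, Malizia and Martinazzi (\cite{MMM}) removed these assumptions and proved the Palais-Smale condition for $n=2$, $P=-\Delta$, $N=0$ and $\rho\notin\Gamma$. They leave open the $Q$-curvature equation and the singular Liouville equation. We settle both cases, in every dimension and for all orders $\alpha_j$.

\begin{theorem}\label{teo:main}
Let $\rho>0$ and let $(u_k)\subset\cH$ satisfy \eqref{PS} and have no convergent subsequence. Then there are a nonempty finite set $\cS\subset M$, numbers $m(x)>0$ for $x\in\cS$, and $0\leq f\in L^1(M)$ such that, along a subsequence:
\begin{itemize}
\item[$(i)$] in the sense of measures,
\[
\rho\,\frac{he^{nu_k}}{\int_Mhe^{nu_k}\,dV}\rightharpoonup f+\Lambda\sum_{x\in\cS}m(x)\delta_x;
\]
\item[$(ii)$] for every $x\in\cS$, either $m(x)\in\N$, or $x=p_j$ for some $j$ and
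\[
m(p_j)=1+\alpha_j-i+i'\quad\mbox{with }i,i'\in\N_0,\ \ 2i<1+\alpha_j;
\]
\item[$(iii)$] if $f\not\equiv0$, then every point of $\cS$ is one of the $p_j$'s, with $m(p_j)\in\N$ and $2m(p_j)<1+\alpha_j$;
\item[$(iv)$] if $\sup_kJ(u_k)<+\infty$, or if $\alpha_j\leq1$ for all $j$, then $f\equiv0$ and $\rho\in\Gamma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:PS}
If $\rho\in\R\setminus\Gamma$, then $J$ satisfies the Palais-Smale condition. If $N=0$ and $h$ is H\"older continuous, in particular for the $Q$-curvature functional, the Palais-Smale condition holds if and only if $\rho\notin\Lambda\N$.
\end{corollary}

\begin{remark}
The threshold $\alpha_j\leq1$ in $(iv)$ is optimal. If some $\alpha_j>1$, we construct, for a whole interval of values of $\rho$, noncompact sequences which satisfy \eqref{PS} and have $f\not\equiv0$. So in that case compactness depends on the energy bound, which is not needed in \cite{MMM}. We do not discuss whether the Palais-Smale condition fails at the points of $\Gamma\setminus\Lambda\N$.
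\end{remark}

The same question arises for Toda systems. Let $n=2$, let $A=(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra of rank $K$, and choose $s_i>0$ so that $(s_ia_{ij})$ is symmetric, hence positive definite. Given $\rho_i>0$ and $0<h_i\in C^1(M)$, the functional on $\cH^K$ is
\[
J_A(w)=\frac12\sum_{i,j}s_ia_{ij}\int_M\langle\nabla w_i,\nabla w_j\rangle\,dV-\sum_is_i\rho_i\log\int_Mh_ie^{(Aw)_i}\,dV.
\]
Compactness of exact solutions is studied in \cite{JLW,LWYZ,LYZ}, and the existence theory again goes through the monotonicity trick (see \cite{BJMR}).

\begin{theorem}\label{teo:Toda}
If $\rho_i\notin4\pi\N$ for all $i$, then every sequence $(w_k)\subset\cH^K$ with $J_A'(w_k)\to0$ has a convergent subsequence.
\end{theorem}

The proof of Theorem \ref{teo:main} starts from the method used by De Marchis, Ianni and Pacella for the Lane-Emden problem with large exponent (\cite[Section 4]{DIP}, which builds on \cite{SW}). There a Pohozaev identity determines the mass at a concentration point, and Green's representation formula turns this mass into a rate of decay, so that no energy is lost away from the bubble.

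Under \eqref{PS} there are no pointwise estimates. However, the error is small in BMO at all scales, and this allows us to compare the masses of consecutive annuli. The Pohozaev identity is applied only to limit profiles, in an integral form similar to those of \cite{HMM,Xu}, so we need no classification of entire solutions. Clusters are handled by an induction on the mass, in the spirit of \cite{LS}. In the singular case this leaves the possibility that $\rho$ has the form in the definition of $\Gamma$ with $\ell$ negative, which we exclude by a lower bound for the energy.

For systems the Pohozaev identity gives only one relation among $K$ masses. We replace it by the zero curvature representation (\cite{LSa}), whose monodromy has been used for exact solutions in \cite{JW,LWYZ}. The new point is that along a Palais-Smale sequence the curvature is small in $L^1$ on small disks.

Section \ref{sec:prel} contains preliminary results. In Section \ref{sec:scaling} we describe the limits of the rescaled sequence. In Section \ref{sec:neck} we show that no mass lies between the scales and compute the local masses. Theorem \ref{teo:main} is proved in Section \ref{sec:conclusion}, the examples and Corollary \ref{cor:PS} in Section \ref{sec:examples}, and Theorem \ref{teo:Toda} in Section \ref{sec:Toda}.

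\section{Preliminary results}\label{sec:prel}

We write $\|\cdot\|$ for the norm of $H^{n/2}(M)$ and $\varphi_B$ for the mean of $\varphi$ over $B$. The notation $r_k\ll t_k$ means $r_k/t_k\to0$. Subsequences are not relabeled.

We use two standard facts about $P$ (see \cite[Chapter 7]{Ta}). The first is G\aa rding's inequality
\begin{equation}\label{garding}
\|\varphi\|^2\leq C\langle P\varphi,\varphi\rangle+C\|\varphi\|_{L^2}^2.
\end{equation}
The second concerns the inverse $\cG$ of $P$ on functions with zero mean, extended by zero on the constants. It is a classical pseudodifferential operator with principal symbol $|\xi|_g^{-n}$. It is therefore bounded from $H^{-n/2}(M)$ to $\cH$, and its kernel is
\begin{equation}\label{green}
G(x,y)=\frac2\Lambda\log\frac1{d(x,y)}+H(x,y),
\end{equation}
with $H$ H\"older continuous on $M\times M$.

The embedding of $H^{n/2}$ into BMO and the John-Nirenberg inequality (see \cite{BN}) give $c,C>0$ such that, for every geodesic ball $B$, including $B=M$,
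\begin{equation}\label{JN}
\frac1{|B|}\int_B\exp\Big(c\,\frac{|\varphi-\varphi_B|}{\|\varphi\|}\Big)dV\leq C\qquad\forall\,\varphi\in\cH\setminus\{0\}.
\end{equation}
Comparing the means on concentric dyadic balls we get
\begin{equation}\label{means}
|\varphi_{B_r(x)}|\leq C(1+|\log r|)\|\varphi\|.
\end{equation}
We also recall that, by Trudinger's inequality, $e^{|\varphi|}$ is bounded in every $L^s(M)$, $s<\infty$, when $\varphi$ is bounded in $\cH$. Finally, $L^q(M)$ embeds compactly in $H^{-n/2}(M)$ for $q>1$, and $h\in L^q(M)$ for some $q>1$.

The next estimate goes back to \cite{BM}.

\begin{lemma}\label{lem:BM}
Let $D$ be a ball of $M$ or of $\R^n$, and let $m,q>0$ satisfy $2mq<1$. Then for every nonnegative measure $\sigma$ on $D$ of mass at most $m$,
\[
\int_D\exp\Big(2nq\int_D\log\frac1{d(x,y)}\,d\sigma(y)\Big)dx\leq C(m,q,D).
\]
\end{lemma}

\begin{proof}
Let $\sigma\neq0$ and $R=1+\operatorname{diam}D$. By Jensen's inequality the integrand is at most
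$\sigma(D)^{-1}\int_D(R/d(x,y))^{2nmq}\,d\sigma(y)$. Since $2nmq<n$, it suffices to integrate in $x$.
\end{proof}

Replacing $u$ by $u+\cG Q$ and $h_0$ by $h_0e^{-n\cG Q}$ changes $J$ by a constant and leaves $he^{nu}$ unchanged. Hence from now on we take $Q$ constant, so that
\[
J(u)=\frac12\langle Pu,u\rangle-\frac\rho n\log\int_Mhe^{nu}\,dV.
\]

Until the end of Section \ref{sec:conclusion}, $(u_k)$ is as in Theorem \ref{teo:main}. We define $L_k\in\R$, $U_k$, $\mu_k$ and $V_k$ by
\[
U_k=he^{n(u_k-L_k)},\quad \mu_k=U_k\,dV,\quad\mu_k(M)=\frac\rho\Lambda,\quad
V_k(x)=\int_M\log\frac1{d(x,y)}\,d\mu_k(y).
\]
Condition \eqref{PS} says that $\zeta_k:=u_k-\Lambda\cG U_k\to0$ in $\cH$. By \eqref{green},
\begin{equation}\label{rep}
U_k=h\exp\big(n(2V_k+\xi_k+\zeta_k-L_k)\big),\qquad \xi_k:=\Lambda\int_MH(\cdot,y)\,d\mu_k(y).
\end{equation}
We may assume that $\mu_k\rightharpoonup\mu$, that $\xi_k\to\xi$ uniformly, and that $\zeta_k\to0$ and $V_k\to V:=\int_M\log\frac1{d(\cdot,y)}\,d\mu(y)$ in $L^1$ and almost everywhere. We set $\alpha(p_j)=\alpha_j$, and $\alpha(x)=0$ at all other points.

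\begin{proposition}\label{prop:global}
Along a subsequence $e^{-nL_k}\to c_\infty\in[0,+\infty)$, and
\begin{equation}\label{mu}
\mu=c_\infty he^{n(2V+\xi)}\,dV+\sum_{x\in\cS}m(x)\delta_x,
\end{equation}
where $\cS$ is finite and nonempty and $m(x)>0$. Moreover $\|u_k\|\to+\infty$. If $c_\infty>0$, then $2m(x)<1+\alpha(x)$ for all $x\in\cS$.
\end{proposition}

\begin{proof}
All but finitely many points $x$ differ from the $p_j$'s and satisfy $\mu(\{x\})<\frac12$. Near such a point $e^{nL_k}U_k$ is bounded in some $L^q$, $q>1$, by \eqref{rep}, \eqref{JN} and Lemma \ref{lem:BM}. By Vitali's theorem it converges there in $L^1$ to the positive function $he^{n(2V+\xi)}$. Since $\mu_k(M)$ is fixed, $e^{-nL_k}$ is bounded, and \eqref{mu} follows.

If $\cS$ were empty, Lemma \ref{lem:BM} on small balls would bound $e^{V_k}$ in every $L^s(M)$. Then $U_k$ would be bounded in some $L^q(M)$, $q>1$, and $u_k=\Lambda\cG U_k+\zeta_k$ would be precompact. So $\cS\neq\emptyset$. It follows that no subsequence of $(u_k)$ is bounded, since Trudinger's inequality would again bound $U_k$ in $L^q(M)$.

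Finally, near $x\in\cS$ we have $he^{2nV}\geq c\,d(\cdot,x)^{n(\alpha(x)-2m(x))}$. If $c_\infty>0$ this function must be integrable, which gives the last assertion.
\end{proof}

\section{Scaling around concentration points}\label{sec:scaling}

A \emph{scaling} is a sequence $(a_k,r_k)\in M\times(0,+\infty)$, with $r_k\to0$, of one of the following kinds:
\begin{itemize}
\item \emph{regular}: $r_k\ll d(a_k,p_j)$ for all $j$; in this case we set $\alpha=0$;
\item \emph{conical}: $a_k=p_j$ for a fixed $j$; in this case we set $\alpha=\alpha_j$.
\end{itemize}
We identify $T_{a_k}M$ isometrically with $\R^n$ and put $\Phi_k(y)=\exp_{a_k}(r_ky)$. Let $\nu_k=\widetilde U_k\,dy$ be the pullback of $\mu_k$ by $\Phi_k$, defined on balls which exhaust $\R^n$. Along a subsequence $\nu_k$ converges, against compactly supported continuous functions, to a finite measure $\nu$. We call $\nu$ the \emph{limit} of the scaling and set
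\[
Z=\Big\{z\neq0:\ \nu(\{z\})\geq\frac12\Big\},\qquad
F_\nu(y)=|y|^{n\alpha}\exp\Big(2n\int_{\R^n}\log\frac{1+|z|}{|y-z|}\,d\nu(z)\Big).
\]

\begin{lemma}\label{lem:scaling}
Along a subsequence there are positive numbers $c_k\to c\in[0,+\infty)$ such that:
\begin{itemize}
\item[$(i)$] $\widetilde U_k/c_k\to F_\nu$ in $L^1_{loc}(\R^n\setminus(Z\cup\{0\}))$, so that $\nu=cF_\nu\,dy$ on this set;
\item[$(ii)$] if $Z\neq\emptyset$, then $c=0$;
\item[$(iii)$] if the scaling is regular, every atom of $\nu$ has mass at least $\frac12$;
\item[$(iv)$] if the scaling is conical and $c>0$, then
\[
L_k=(1+\alpha)\log r_k+2\int_M\log\frac1{r_k+d(a_k,x)}\,d\mu_k(x)+o(|\log r_k|).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Locally uniformly in $y$ we have $h(\Phi_k(y))=h_k|y|^{n\alpha}(1+o(1))$. Here $h_k=h(a_k)$ in the regular case, and $h_k$ is a fixed positive multiple of $r_k^{n\alpha}$ in the conical case. Define
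\begin{align*}
\widetilde V_k(y)&=\int_M\log\frac{r_k+d(a_k,x)}{d(\Phi_k(y),x)}\,d\mu_k(x),\qquad
\widetilde\zeta_k=\zeta_k\circ\Phi_k-(\zeta_k)_{B_{r_k}(a_k)},\\
c_k&=r_k^nh_k\exp\Big(2n\int_M\log\frac1{r_k+d(a_k,x)}\,d\mu_k(x)+n\xi_k(a_k)+n(\zeta_k)_{B_{r_k}(a_k)}-nL_k\Big).
\end{align*}
Since the $\xi_k$ are equicontinuous, \eqref{rep} becomes
\begin{equation}\label{rescaled}
\widetilde U_k=c_k|y|^{n\alpha}e^{2n\widetilde V_k+n\widetilde\zeta_k}(1+o(1)),
\end{equation}
with $o(1)$ locally uniform. By \eqref{JN} and $\|\zeta_k\|\to0$, we have $\widetilde\zeta_k\to0$ in $L^1_{loc}$, and $e^{|\widetilde\zeta_k|}$ is bounded in $L^s_{loc}$ for every $s<\infty$.

Let $|y|\leq R$, with $R\geq1$, and let $R'\geq2R$. The points outside $B_{R'r_k}(a_k)$ contribute $O(R/R')$ to $\widetilde V_k(y)$. On bounded sets $d(\Phi_k(y),\Phi_k(z))=r_k|y-z|(1+o(1))$. Also, the logarithmic potentials of weakly convergent measures on a fixed ball converge in $L^1_{loc}$. Letting $k\to+\infty$ and then $R'\to+\infty$ we obtain
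\[
\widetilde V_k\to\int_{\R^n}\log\frac{1+|z|}{|\cdot-z|}\,d\nu(z)\quad\mbox{in }L^1_{loc}(\R^n).
\]
Thus $\widetilde U_k/c_k\to F_\nu$ almost everywhere, along a subsequence.

Suppose that $\nu(\{z\})<\frac12$. Then $\nu_k(B_{2\eps}(z))\leq m<\frac12$ for some $\eps>0$ and all large $k$. On $B_\eps(z)$, the contribution to $\widetilde V_k$ of the mass outside $\Phi_k(B_{2\eps}(z))$ is bounded above. So Lemma \ref{lem:BM} bounds $e^{2n\widetilde V_k}$ in $L^q(B_\eps(z))$ for some $q>1$. If $z\neq0$, or if the scaling is regular, \eqref{rescaled} and Vitali's theorem give $\widetilde U_k/c_k\to F_\nu$ in $L^1$ near $z$. Since $F_\nu>0$ and the masses are bounded, $(c_k)$ is bounded. This proves $(i)$ and $(iii)$.

Near $z\in Z$ we have $F_\nu\geq C^{-1}|y-z|^{-n}$, while $cF_\nu$ is integrable. This gives $(ii)$. Finally, if $c>0$ then $\log c_k=O(1)$, and $(iv)$ follows from the definition of $c_k$ and \eqref{means}.
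\end{proof}

After passing to a subsequence, a scaling is therefore of exactly one of three types:
\begin{itemize}
\item \emph{empty}: $\nu(\R^n\setminus\{0\})=0$;
\item \emph{atomic}: $Z\neq\emptyset$, and $\nu$ is supported in $Z\cup\{0\}$;
\item \emph{a bubble}: $c>0$, and $\nu=\nu(\{0\})\delta_0+cF_\nu\,dy$.
\end{itemize}
The mass of a bubble is determined by a Pohozaev identity.

\begin{proposition}\label{prop:poho}
The limit of a bubble satisfies
\begin{equation}\label{poho}
\nu(\{0\})+\nu(\R^n)=1+\alpha.
\end{equation}
\end{proposition}

\begin{proof}
Let $U=cF_\nu$, $\sigma=\int_{\R^n}U\,dy\in(0,+\infty)$ and $\beta=\alpha-2\nu(\{0\})$. Then
\[
U=c|y|^{n\beta}e^{2nW},\qquad W(y)=\int_{\R^n}\log\frac{1+|z|}{|y-z|}\,U(z)\,dz.
\]
Lemma \ref{lem:BM} on small balls gives $U\in L^s_{loc}(\R^n\setminus\{0\})$ for all $s<\infty$. Hence $W$ is $C^1$ away from the origin, with $\nabla W(y)=-\int\frac{y-z}{|y-z|^2}U(z)\,dz$. For a vector field $X\in C^1_c(\R^n\setminus\{0\})$ we expand $\int\operatorname{div}(UX)\,dy=0$ and symmetrize the double integral. This gives
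\[
\int_{\R^n}\Big(\operatorname{div}X+n\beta\frac{\langle X,y\rangle}{|y|^2}\Big)U\,dy
=n\iint\frac{\langle X(y)-X(z),y-z\rangle}{|y-z|^2}\,U(y)U(z)\,dy\,dz.
\]
We take $X(y)=(\chi(y/R)-\chi(Ry))\,y$, where $\chi\in C_c^\infty(\R^n)$ equals $1$ near $0$. These fields are Lipschitz uniformly in $R$. On any compact subset of $\R^n\setminus\{0\}$ they equal $y$ for large $R$. By dominated convergence, $n(1+\beta)\sigma=n\sigma^2$. Hence $\sigma=1+\alpha-2\nu(\{0\})$, which is \eqref{poho}.
\end{proof}

\section{No mass between the scales}\label{sec:neck}

To a nonempty scaling we associate its \emph{mass interval} $\big(\nu(\{0\}),\nu(\R^n)\big)$. For an atomic scaling it has length at least $\frac12$. For a bubble, by \eqref{poho}, its midpoint is $\frac{1+\alpha}2$.

Consider two scalings with the same centers, radii $r_k,r_k'$ and limits $\nu,\nu'$. If $r_k/r_k'$ has a finite positive limit, then $\nu$ and $\nu'$ differ by a dilation. If $r_k\ll r'_k$, then
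\begin{equation}\label{order}
\nu(\R^n)\leq\nu'(\{0\}).
\end{equation}

\begin{lemma}\label{lem:neck}
Let $(a_k,t_k)$ be an empty scaling with limit $m\delta_0$, $m>0$. Along a subsequence there are nonempty scalings $(a_k,r_k^i)$, with $r^1_k\ll\cdots\ll r^l_k\ll t_k$, whose mass intervals are disjoint and have closures with union $[0,m]$. At most one of them is a bubble.
\end{lemma}

\begin{proof}
If $r_k\leq t_k$, then $(a_k,r_k)$ is a scaling of the same kind as $(a_k,t_k)$. If it is nonempty, then $r_k\ll t_k$.

Consider, along any subsequence, a family of nonempty scalings with centers $a_k$ and radii $r_k^1\ll\cdots\ll r_k^l\ll t_k$. By \eqref{order} their mass intervals are disjoint and lie in $(0,m)$. Thus at most one is a bubble, and $l\leq2m+1$. We choose a subsequence and a family for which $l\geq0$ is maximal.

Assume that the closures of the intervals do not cover $[0,m]$. Then there is an interval $[m_1,m_2]\subset(0,m)$, with $m_1<m_2$, which meets none of these closures and does not contain $\frac{1+\alpha}2$. For large $k$ choose $s_k<s_k'<t_k$ such that
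\[
\mu_k(B_{s_k}(a_k))=m_1,\qquad\mu_k(B_{s'_k}(a_k))=m_2,
\]
and set $\tau_k(r)=\mu_k(B_{2r}(a_k)\setminus B_r(a_k))$.

Take any $r_k\in[s_k,s_k']$, along any subsequence. The ratio $r_k/r_k^i$ has no finite positive limit point, since otherwise $\mu_k(B_{r_k}(a_k))$ would accumulate in the closure of the $i$-th mass interval. By maximality every limit of the scaling $(a_k,r_k)$ has the form $m'\delta_0$, and $m'\in[m_1,m_2]$. For such a limit $F_\nu=|y|^{n(\alpha-2m')}$, and Lemma \ref{lem:scaling}-$(i)$ gives
\[
\tau_k(r_k)\to0,\qquad\frac{\tau_k(2r_k)}{\tau_k(r_k)}\to2^{n(1+\alpha-2m')}.
\]
The exponent $1+\alpha-2m'$ does not vanish on $[m_1,m_2]$. As $r_k$ was arbitrary, $\sup_{[s_k,s_k']}\tau_k\to0$, and there is $\theta\in(0,1)$ such that for large $k$ one of the inequalities
\[
\tau_k(2r)\leq\theta\,\tau_k(r),\qquad \tau_k(r)\leq\theta\,\tau_k(2r)
\]
holds for all $r\in[s_k,s_k']$. In either case we can sum a geometric series:
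\[
m_2-m_1\leq\sum_{i\geq0:\ 2^is_k\leq s_k'}\tau_k(2^is_k)\leq\frac1{1-\theta}\sup_{[s_k,s_k']}\tau_k\to0.
\]
This is a contradiction.
\end{proof}

Every atom gives rise to an empty scaling. Indeed, let $z\neq0$ be an atom, of mass $m$, of the limit of $(a_k,r_k)$. If $\eps_k\to0$ slowly enough, then $\mu_k(B_{\eps_k^2r_k}(\Phi_k(z)))\to m$. Also $\limsup_k\mu_k(B_{R\eps_kr_k}(\Phi_k(z)))\leq m$ for every $R$. Hence
\begin{equation}\label{zoom}
(\Phi_k(z),\eps_kr_k)\ \mbox{ is a regular scaling with limit }m\delta_0.
\end{equation}
In the same way, if $x\in\cS$ and $t_k\to0$ slowly enough, then $(x,t_k)$ is a scaling with limit $m(x)\delta_0$.

\begin{proposition}\label{prop:integer}
If a regular scaling $(a_k,t_k)$ has limit $m\delta_0$ with $m>0$, then $m\in\N$. Consequently the mass interval of every atomic scaling has integer length.
\end{proposition}

\begin{proof}
We have $m\geq\frac12$ by Lemma \ref{lem:scaling}-$(iii)$. Choose $\lambda_k>0$ and $b_k\in\overline{B_{t_k}(a_k)}$ such that
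\[
\mu_k(B_{\lambda_k}(b_k))=\max_{b\in\overline{B_{t_k}(a_k)}}\mu_k(B_{\lambda_k}(b))=\frac14.
\]
Since the limit at scale $t_k$ is $m\delta_0$, we have $\lambda_k+d(a_k,b_k)\ll t_k$. So $(b_k,t_k)$ is also a regular scaling with limit $m\delta_0$.

The limit of $(b_k,\lambda_k)$ is nonzero and has no atom of mass greater than $\frac14$. By Lemma \ref{lem:scaling}-$(iii)$ it has no atoms at all. Hence this scaling is a bubble, and by \eqref{poho} its mass interval is $(0,1)$. In particular $m\geq1$.

Now apply Lemma \ref{lem:neck} to $(b_k,t_k)$. One of the resulting intervals meets $(0,1)$. By \eqref{order} its radius is comparable to $\lambda_k$, so this member of the family is a bubble with interval $(0,1)$. The other members are atomic. Therefore $m-1$ is a finite, possibly empty, sum of masses of atoms away from the origin. Each of these masses is at most $m-1$. By \eqref{zoom} and induction on $\lceil m\rceil$, each is an integer, and so is $m$.

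The second assertion follows from the first and \eqref{zoom}.
\end{proof}

\begin{proposition}\label{prop:masses}
Along a subsequence there is a set $I\subset\{j:p_j\in\cS\}$ with the following properties.
\begin{itemize}
\item[$(i)$] If $x\in\cS\setminus\{p_j:j\in I\}$, then $m(x)\in\N$.
\item[$(ii)$] If $j\in I$, there is a conical scaling $(p_j,r_{j,k})$ which is a bubble, and
\[
m(p_j)=1+\alpha_j-i_j+i'_j,\qquad i_j,i_j'\in\N_0,\quad 2i_j<1+\alpha_j.
\]
\end{itemize}
\end{proposition}

\begin{proof}
At points different from the $p_j$'s we use Proposition \ref{prop:integer}. If $p_j\in\cS$, we apply Lemma \ref{lem:neck} to a conical scaling with limit $m(p_j)\delta_0$. If all the resulting scalings are atomic, then $m(p_j)\in\N$.

Otherwise exactly one is a bubble, and we put $j\in I$. The intervals below and above that of the bubble have integer total lengths $i_j$ and $i_j'$. By \eqref{poho} the interval of the bubble is $(i_j,1+\alpha_j-i_j)$, and $(ii)$ follows.
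\end{proof}

\section{Conclusion of the proof of Theorem \ref{teo:main}}\label{sec:conclusion}

If $c_\infty=0$, then \eqref{mu} and Proposition \ref{prop:masses} give
\begin{equation}\label{ell}
\frac\rho\Lambda=\ell+\sum_{j\in I}(1+\alpha_j)\quad\mbox{for some }\ell\in\Z.
\end{equation}
Because of the integers $i_j$, the local analysis does not determine the sign of $\ell$. We get it from the energy.

\begin{proposition}\label{prop:energy}
If $\sup_kJ(u_k)<+\infty$, then $c_\infty=0$ and
\[
\sum_{j\in I}(1+\alpha_j)\leq\frac\rho\Lambda.
\]
\end{proposition}

\begin{proof}
Let $v_k=\Lambda\cG U_k=u_k-\zeta_k$ and $E_k=\int_MV_k\,d\mu_k$. By \eqref{green}, $(v_k)$ is bounded in $L^2(M)$ and
\[
\langle Pv_k,v_k\rangle=\Lambda\int_Mv_k\,d\mu_k=2\Lambda E_k+O(1).
\]
By \eqref{garding}, $\|v_k\|^2\leq CE_k+C$. Since $\|u_k\|\to+\infty$ and $\|\zeta_k\|\to0$, we get $E_k\to+\infty$ and
\[
J(u_k)=(\Lambda+o(1))E_k-\rho L_k.
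\]
The assumption then implies $L_k\to+\infty$, so $c_\infty=0$. It also gives
\begin{equation}\label{upper}
E_k\leq\Big(\frac\rho\Lambda+o(1)\Big)L_k.
\end{equation}

Fix $\delta>0$ so that the balls $B_\delta(p_j)$ are disjoint. For $j\in I$ set
\[
m_{j,k}(r)=\mu_k(B_r(p_j)),\qquad E_{j,k}=\int_{r_{j,k}}^\delta m_{j,k}(r)^2\,\frac{dr}r.
\]
If $x,y\in B_\delta(p_j)$ and $t=\max\{d(x,p_j),d(y,p_j)\}$, then $\log\frac1{d(x,y)}\geq\int_t^\delta\frac{dr}r-C$. For all other pairs the logarithm is bounded below. By Fubini's theorem,
\begin{equation}\label{lower}
E_k\geq\sum_{j\in I}E_{j,k}-C.
\end{equation}

Fix $j\in I$ and put $b=1+\alpha_j$. Again by Fubini's theorem,
\[
\int_M\log\frac1{r_{j,k}+d(p_j,x)}\,d\mu_k(x)=\int_{r_{j,k}}^\delta m_{j,k}(r)\,\frac{dr}r+O(1).
\]
Since $(p_j,r_{j,k})$ is a bubble, Lemma \ref{lem:scaling}-$(iv)$ gives
\[
L_k=\int_{r_{j,k}}^\delta\big(2m_{j,k}(r)-b\big)\frac{dr}r+o(|\log r_{j,k}|).
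\]
Moreover $m_{j,k}(r_{j,k})$ is bounded away from zero, so $|\log r_{j,k}|\leq CE_{j,k}$ for large $k$. The inequality $b(2m-b)\leq m^2$ now yields
\[
(1+\alpha_j)L_k\leq(1+o(1))E_{j,k}.
\]
We sum over $j\in I$, use \eqref{lower} and \eqref{upper}, and divide by $L_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Assertion $(i)$ is \eqref{mu}, with $f=\Lambda c_\infty he^{n(2V+\xi)}$. Assertion $(ii)$ is contained in Proposition \ref{prop:masses}.

If $f\not\equiv0$, then $2m(x)<1+\alpha(x)$ on $\cS$ by Proposition \ref{prop:global}. This excludes the points different from the $p_j$'s, where $m(x)\geq1$. It also excludes the points $p_j$ with $j\in I$, where $m(p_j)\geq1+\alpha_j-i_j>\frac{1+\alpha_j}2$. This proves $(iii)$.

If all $\alpha_j\leq1$, then $f\equiv0$ by $(iii)$, and $i_j=0$ for all $j\in I$. Hence \eqref{ell} holds with $\ell\geq0$. If instead $\sup_kJ(u_k)<+\infty$, then $f\equiv0$ and $\ell\geq0$ by Proposition \ref{prop:energy}. In both cases $\rho\in\Gamma$, which is $(iv)$.
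\end{proof}

\section{Noncompact sequences}\label{sec:examples}

Part $(i)$ of the next result is known on surfaces (see \cite{MMM} and the references there).

\begin{proposition}\label{prop:examples}
Let $Q=\rho/|M|$ and let $h_0$ be H\"older continuous.
\begin{itemize}
\item[$(i)$] If $\rho\in\Lambda\N$, then $J$ does not satisfy the Palais-Smale condition.
\item[$(ii)$] If $\alpha_1>1$, there is $\eps>0$ such that for every $\rho\in(\Lambda,\Lambda+\eps)$ some sequence satisfies the assumptions of Theorem \ref{teo:main}, with $\cS=\{p_1\}$, $m(p_1)=1$ and $f\not\equiv0$.
\end{itemize}
\end{proposition}

\begin{proof}
Below $\delta\to0$, and $\theta>0$ is an exponent which may change from line to line. We first observe that, for fixed $q>1$,
\begin{equation}\label{small}
\|e_\delta\|_{L^1}=O(\delta^\theta),\quad\|e_\delta\|_{L^q}=O(\delta^{-C})\quad\Longrightarrow\quad e_\delta\to0\ \mbox{ in }\cH^*.
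\end{equation}
Indeed, for $s=|\log\delta|$ interpolation gives $\|e_\delta\|_{L^{s/(s-1)}}=O(\delta^\theta)$, while $\|\varphi\|_{L^s}\leq Cs\|\varphi\|$ by \eqref{JN}.

Let $\gamma^{-1}=\int_{\R^n}(1+|z|^2)^{-n}dz$ and $\omega_{\lambda,a}=\gamma\lambda^n(\lambda^2+d(\cdot,a)^2)^{-n}$. On $\R^n$ one has
\[
2\gamma\int_{\R^n}\log\frac1{|y-z|}\,\frac{dz}{(1+|z|^2)^n}=-\log(1+|y|^2).
\]
This follows by stereographic projection, since the uniform measure on $S^n$ has constant logarithmic potential on $S^n$; the additive constant is fixed by letting $|y|\to\infty$. With \eqref{green} it gives, uniformly in $x$ and $a$,
\begin{equation}\label{expansion}
\Lambda\,\cG\omega_{\lambda,a}(x)=-\log(\lambda^2+d(x,a)^2)+\Lambda H(x,a)+O(\lambda^\theta).
\end{equation}
To see this, note that $\omega_{\lambda,a}$ has total mass $1+O(\lambda^\theta)$ and mass $O((\lambda/r)^n)$ outside $B_r(a)$. If $d(x,a)\leq\lambda^{1/2}$, use the Euclidean identity in normal coordinates on $B_{\lambda^{1/4}}(a)$. Otherwise use $\log d(x,y)=\log d(x,a)+O(\lambda^{1/4})$ for $y\in B_{\lambda^{3/4}}(a)$.

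\medskip

$(i)$: let $\rho=\ell\Lambda$ and fix distinct points $a_1,\ldots,a_\ell$ different from the $p_j$'s. Set
\[
\Theta=h\exp\Big(n\Lambda\sum_iH(\cdot,a_i)\Big),\qquad
\gamma\lambda_i^n=\delta^n\,\Theta(a_i)\prod_{i'\neq i}d(a_i,a_{i'})^{-2n},
\]
and let $\omega=\sum_i\omega_{\lambda_i,a_i}$, $u_\delta=\Lambda\cG\omega$. By \eqref{expansion},
\[
\delta^nhe^{nu_\delta}=(1+O(\delta^\theta))\,\delta^n\,\Theta\prod_i(\lambda_i^2+d(\cdot,a_i)^2)^{-n}.
\]
This equals $(1+O(\delta^\theta))\omega_{\lambda_i,a_i}$ on $B_{\sqrt\delta}(a_i)$ and has integral $O(\delta^\theta)$ outside these balls. Hence $\|\delta^nhe^{nu_\delta}-\omega\|_{L^1}=O(\delta^\theta)$, and by \eqref{small}
\[
J'(u_\delta)=\Lambda\omega-\rho\,\frac{he^{nu_\delta}}{\int_Mhe^{nu_\delta}\,dV}\to0\quad\mbox{in }\cH^*.
\]
Both $\frac12\langle Pu_\delta,u_\delta\rangle=\frac\Lambda2\int_M\omega u_\delta\,dV$ and $\frac\rho n\log\int_Mhe^{nu_\delta}\,dV$ equal $\rho|\log\delta|+O(1)$. So $J(u_\delta)$ is bounded while $\|u_\delta\|\to+\infty$.

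\medskip

$(ii)$: write $p=p_1$ and $\alpha=\alpha_1$. The weight $\hat h=he^{n\Lambda G(\cdot,p)}$ has order $\alpha-2>-1$ at $p$, so it lies in some $L^q$, $q>1$. If $\rho-\Lambda>0$ is small, the implicit function theorem in $C^0(M)$ gives a solution of
\[
\hat u=\cG f,\qquad f=\kappa\,\hat he^{n\hat u},\qquad\kappa=\frac{\rho-\Lambda}{\int_M\hat he^{n\hat u}\,dV}.
\]
It is H\"older continuous by \eqref{green}. Thus $f=\Theta\,d(\cdot,p)^{n\alpha-2n}$, with $\Theta$ positive and H\"older continuous near $p$.

Choose $a$ with $d(a,p)=\delta$, define $\lambda$ by $\Lambda\gamma\lambda^n=\Theta(p)\delta^{n\alpha}$, and let $u_\delta=\hat u+\Lambda\cG\omega_{\lambda,a}$. Note that $\lambda/\delta=O(\delta^{\alpha-1})$. By \eqref{expansion},
\[
\kappa he^{nu_\delta}=(1+O(\delta^\theta))\,\Theta\,d(\cdot,p)^{n\alpha}\,(\lambda^2+d(\cdot,a)^2)^{-n}.
\]
This equals $(1+O(\delta^\theta))\Lambda\omega_{\lambda,a}$ on $B_{\sqrt{\lambda\delta}}(a)$, and $(1+O(\delta^\theta))f$ outside $B_{\sqrt\delta}(p)$. Its integral over the remaining region is at most
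\[
C\Big(\frac\lambda\delta\Big)^{n/2}+C\int_{2\delta}^{\sqrt\delta}r^{n(\alpha-1)}\,\frac{dr}r=O(\delta^\theta).
\]
Hence $\|\kappa he^{nu_\delta}-f-\Lambda\omega_{\lambda,a}\|_{L^1}=O(\delta^\theta)$. In particular $\kappa\int_Mhe^{nu_\delta}\,dV=\rho+O(\delta^\theta)$. By \eqref{small} we get $J'(u_\delta)\to0$. The measures in Theorem \ref{teo:main}-$(i)$ converge to $f+\Lambda\delta_p$, so no subsequence converges in $\cH$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PS}]
For $\rho>0$ we combine Theorem \ref{teo:main}-$(iv)$ and Proposition \ref{prop:examples}-$(i)$. The reduction to constant $Q$ preserves the H\"older continuity of $h_0$.

Let $\rho\leq0$ and assume \eqref{PS}. Then $u_k=\rho\,\cG f_k+\zeta_k$, where $f_k=he^{nu_k}/\int_Mhe^{nu_k}\,dV$ and $\zeta_k\to0$ in $\cH$. Since $G$ is bounded below, $u_k\leq C+\zeta_k$. By Jensen's inequality $\int_Mhe^{nu_k}\,dV\geq c>0$. So $(f_k)$ is bounded in some $L^q$, $q>1$, and $(u_k)$ is precompact.
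\end{proof}

\section{Proof of Theorem \ref{teo:Toda}}\label{sec:Toda}

Here $n=2$ and $P=-\Delta$. The role of Proposition \ref{prop:poho} is played by the following inequality.

\begin{lemma}\label{lem:holonomy}
Let $D\subset\mathbb C$ be a disk. In a neighborhood of $\overline D$, let $v_i\in W^{2,2}$ and $\psi_i\in H^1$ be real functions such that
\[
-\Delta v_i=\phi_i^2,\qquad\phi_i:=\exp\Big(\frac12(Av)_i+\psi_i\Big),\qquad i=1,\ldots,K.
\]
Then, with $C$ depending only on $A$, for every $l$,
\begin{equation}\label{holonomy}
\Big|\exp\Big(\frac{\mathrm i}2\int_D\phi_l^2\,dx\Big)-1\Big|
\leq C\sum_i\Big(\int_D\phi_i|\nabla\psi_i|\,dx+\int_{\partial D}\phi_i\,ds\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take Chevalley generators satisfying
\[
[\mathsf H_i,\mathsf H_j]=0,\quad[\mathsf H_j,\mathsf E_i]=a_{ij}\mathsf E_i,\quad[\mathsf H_j,\mathsf F_i]=-a_{ij}\mathsf F_i,\quad[\mathsf E_i,\mathsf F_j]=\delta_{ij}\mathsf H_i.
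\]
Let them act on the direct sum of the fundamental representations. This space has a Hermitian product for which $\mathsf H_i^*=\mathsf H_i$ and $\mathsf E_i^*=\mathsf F_i$. It contains unit highest weight vectors $\mathsf e_l$ with $\mathsf H_i\mathsf e_l=\delta_{il}\mathsf e_l$. Define the skew-Hermitian connection form
\[
\cA=X\,dz-X^*d\bar z,\qquad X=\frac12\sum_i\big(\partial_zv_i\,\mathsf H_i+\phi_i\mathsf E_i\big).
\]
Its curvature is $\mathcal F=d\cA+\cA\wedge\cA=-(\partial_{\bar z}X+\partial_zX^*+[X,X^*])\,dz\wedge d\bar z$, and
\[
\partial_{\bar z}X+\partial_zX^*+[X,X^*]
=\frac14\sum_i(\Delta v_i+\phi_i^2)\mathsf H_i+\frac12\sum_i\phi_i\big(\partial_{\bar z}\psi_i\,\mathsf E_i+\partial_z\psi_i\,\mathsf F_i\big).
\]
The first sum vanishes, so $|\mathcal F|\leq C\sum_i\phi_i|\nabla\psi_i|$.

By Duhamel's formula, the parallel transports of two skew-Hermitian forms along a curve differ by at most the integral of the norm of their difference. We apply this twice to the holonomy $T$ of $\cA$ along $\partial D$.

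First, we claim that
\begin{equation}\label{stokes}
|T-\mathrm{Id}|\leq C\int_D|\mathcal F|\,dx.
\end{equation}
If $\cA$ is smooth, parallel transport along the radii gives a unitary gauge in which $\cA(\partial_r)=0$. In this gauge $\partial_r(\cA(\partial_\vartheta))=\mathcal F(\partial_r,\partial_\vartheta)$, so $\int_{\partial D}|\cA|\,ds\leq C\int_D|\mathcal F|\,dx$. The change of gauge conjugates $T$ by a unitary matrix, and \eqref{stokes} follows. In general $\cA\in W^{1,q}\cap L^2$ for $q<2$. Under mollification the curvatures converge in $L^1(D)$ and the traces converge in $L^1(\partial D)$, so \eqref{stokes} passes to the limit.

Second, along $\partial D$ the form $\cA$ differs from $\frac{\mathrm i}2\sum_i\partial_rv_i\,\mathsf H_i\,ds$ by at most $C\sum_i\phi_i\,ds$. The $\mathsf H_i$ commute and $\int_{\partial D}\partial_rv_i\,ds=-\int_D\phi_i^2\,dx$. Therefore
\[
\Big|T-\exp\Big(\frac{\mathrm i}2\sum_i\mathsf H_i\int_D\phi_i^2\,dx\Big)\Big|\leq C\sum_i\int_{\partial D}\phi_i\,ds.
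\]
We combine this with \eqref{stokes} and evaluate on $\mathsf e_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:Toda}]
Let
\[
U_{i,k}=\rho_i\,\frac{h_ie^{(Aw_k)_i}}{\int_Mh_ie^{(Aw_k)_i}\,dV},\qquad\mu_{i,k}=U_{i,k}\,dV,\qquad v_{i,k}=\cG U_{i,k}.
\]
Since $(s_ia_{ij})$ is invertible, $J_A'(w_k)\to0$ means that $w_k-v_k\to0$ in $\cH^K$. Hence
\[
U_{i,k}=c_{i,k}\,h_i\exp\big((Av_k)_i+\zeta_{i,k}\big),\qquad\zeta_{i,k}\to0\ \mbox{ in }\cH,
\]
where $c_{i,k}$ is bounded by Jensen's inequality. Along a subsequence $c_{i,k}\to c_i$, $\mu_{i,k}\rightharpoonup\mu_i$, and almost everywhere $\zeta_{i,k}\to0$ and $v_{i,k}\to v_i:=\cG\mu_i$.

Since $a_{ii}=2$, $a_{ij}\leq0$ for $i\neq j$ and $v_{j,k}\geq-C$, we have $(Av_k)_i\leq2v_{i,k}+C$. Let $\cS$ be the finite set of points at which some $\mu_i$ has an atom of mass at least $2\pi$. Near any other point all the $U_{i,k}$ are bounded in some $L^q$, $q>1$, by Lemma \ref{lem:BM} and \eqref{JN}. If $\cS=\emptyset$, then $(w_k)$ is precompact. So we assume $\cS\neq\emptyset$ and look for a contradiction. By Vitali's theorem,
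\begin{equation}\label{mui}
\mu_i=f_i\,dV+4\pi\sum_{x\in\cS}m_i(x)\delta_x,\qquad f_i=c_ih_ie^{(Av)_i}\in L^1(M).
\end{equation}

We first show that $m_i(x)\in\N_0$. Take an isothermal coordinate $z$ centered at $x\in\cS$, and let $\phi_{i,k}^2$ be the density of $\mu_{i,k}$ in this coordinate. After adding fixed smooth functions to the $v_{i,k}$, we are in the setting of Lemma \ref{lem:holonomy}. Up to a constant, $\psi_{i,k}$ is the sum of $\frac12\zeta_{i,k}$ and a fixed $C^1$ function. So on $D_r=\{|z|<r\}$, uniformly in small $r$,
\[
\int_{D_r}\phi_{i,k}|\nabla\psi_{i,k}|\,dx\leq Cr+o(1).
\]
We average \eqref{holonomy} over $r\in(\delta,2\delta)$ and use the Cauchy-Schwarz inequality:
\[
\frac1\delta\int_\delta^{2\delta}\big|e^{\mathrm i\mu_{l,k}(D_r)/2}-1\big|\,dr
\leq C\delta+o(1)+C\sum_i\mu_{i,k}(D_{2\delta}\setminus D_\delta)^{1/2}.
\]
Letting $k\to+\infty$ and then $\delta\to0$ we obtain $e^{2\pi\mathrm i\,m_l(x)}=1$, as claimed.

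Since $\mu_i(M)=\rho_i$ is positive and not in $4\pi\N$, \eqref{mui} now forces $c_i>0$ for every $i$. Fix $x\in\cS$ and write $m=(m_i(x))\neq0$. As $\sum_is_im_i(Am)_i>0$ and $Am$ has integer entries, the set $I=\{i:(Am)_i\geq1\}$ is nonempty. The functions $g_j=\cG f_j$ are bounded below, and $e^{g_j}$ lies in every $L^s$ by Lemma \ref{lem:BM}. Near $x$,
\[
\log f_i=2(Am)_i\log\frac1{d(\cdot,x)}+(Ag)_i+O(1).
\]
For $j\notin I$ this gives $f_j\leq Ce^{2g_j}$, so $g_j$ is bounded near $x$.

The submatrix $(a_{ij})_{i,j\in I}$ is the Cartan matrix of a semisimple Lie algebra, so its inverse has nonnegative entries. Normalizing a row of this inverse, we find $\theta_i\geq0$ with $\sum_{i\in I}\theta_i=1$ and $\sum_{i\in I}\theta_ia_{ij}\geq0$ for all $j\in I$. Then, near $x$,
\[
\sum_{i\in I}\theta_if_i\geq\prod_{i\in I}f_i^{\theta_i}\geq c\,d(\cdot,x)^{-2}.
\]
This contradicts the integrability of the $f_i$.
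\end{proof}

\begin{thebibliography}{99}

\bibitem{BDM} D. Bartolucci, F. De Marchis, A. Malchiodi, \emph{Supercritical conformal metrics on surfaces with conical singularities}, Int. Math. Res. Not. (2011).

\bibitem{BMo} D. Bartolucci, E. Montefusco, \emph{Blow-up analysis, existence and qualitative properties of solutions for the two-dimensional Emden-Fowler equation with singular potential}, Math. Methods Appl. Sci. 30 (2007).

\bibitem{BT} D. Bartolucci, G. Tarantello, \emph{Liouville type equations with singular data and their applications to periodic multivortices for the electroweak theory}, Comm. Math. Phys. 229 (2002).

\bibitem{BJMR} L. Battaglia, A. Jevnikar, A. Malchiodi, D. Ruiz, \emph{A general existence result for the Toda system on compact surfaces}, Adv. Math. 285 (2015).

\bibitem{BM} H. Brezis, F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).

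\bibitem{BN} H. Brezis, L. Nirenberg, \emph{Degree theory and BMO. I. Compact manifolds without boundaries}, Selecta Math. 1 (1995).

\bibitem{DIP} F. De Marchis, I. Ianni, F. Pacella, \emph{Asymptotic profile of positive solutions of Lane-Emden problems in dimension two}, J. Fixed Point Theory Appl. 19 (2017).

\bibitem{DM} Z. Djadli, A. Malchiodi, \emph{Existence of conformal metrics with constant $Q$-curvature}, Ann. of Math. 168 (2008).

\bibitem{DR} O. Druet, F. Robert, \emph{Bubbling phenomena for fourth-order four-dimensional PDEs with exponential growth}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem{HMM} A. Hyder, G. Mancini, L. Martinazzi, \emph{Local and nonlocal singular Liouville equations in Euclidean spaces}, Int. Math. Res. Not. (2021).

\bibitem{JSY} A. Jevnikar, Y. Sire, W. Yang, \emph{Prescribing $Q$-curvature on even-dimensional manifolds with conical singularities}, Rev. Mat. Iberoam. 41 (2025).

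\bibitem{JLW} J. Jost, C.-S. Lin, G. Wang, \emph{Analytic aspects of the Toda system. II. Bubbling behavior and existence of solutions}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{JW} J. Jost, G. Wang, \emph{Classification of solutions of a Toda system in $\R^2$}, Int. Math. Res. Not. (2002).

\bibitem{LSa} A. N. Leznov, M. V. Saveliev, \emph{Group-theoretical methods for integration of nonlinear dynamical systems}, Birkh\"auser, 1992.

\bibitem{LS} Y. Y. Li, I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994).

\bibitem{LWYZ} C.-S. Lin, J. Wei, W. Yang, L. Zhang, \emph{On rank-2 Toda systems with arbitrary singularities: local mass and new estimates}, Anal. PDE 11 (2018).

\bibitem{LYZ} C.-S. Lin, W. Yang, X. Zhong, \emph{A priori estimates of Toda systems, I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$}, J. Differential Geom. 114 (2020).

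\bibitem{Mal} A. Malchiodi, \emph{Compactness of solutions to some geometric fourth-order equations}, J. Reine Angew. Math. 594 (2006).

\bibitem{MMM} A. Malchiodi, F. Malizia, L. Martinazzi, \emph{Quantization for Palais-Smale sequences of the Liouville functional on closed surfaces}, arXiv:2609.21851 (2026).

\bibitem{Mz} F. Malizia, \emph{Compactness of Palais-Smale sequences with controlled Morse index for a Liouville type functional}, Adv. Calc. Var. (2025).

\bibitem{Mar} L. Martinazzi, \emph{Concentration-compactness phenomena in the higher order Liouville's equation}, J. Funct. Anal. 256 (2009).

\bibitem{Nd} C. B. Ndiaye, \emph{Constant $Q$-curvature metrics in arbitrary dimension}, J. Funct. Anal. 251 (2007).

\bibitem{OS} H. Ohtsuka, T. Suzuki, \emph{Palais-Smale sequence relative to the Trudinger-Moser inequality}, Calc. Var. Partial Differential Equations 17 (2003).

\bibitem{SW} S. Santra, J. Wei, \emph{Asymptotic behavior of solutions of a biharmonic Dirichlet problem with large exponents}, J. Anal. Math. 115 (2011).

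\bibitem{St} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).

\bibitem{Ta} M. E. Taylor, \emph{Partial differential equations II}, Springer, 1996.

\bibitem{Xu} X. Xu, \emph{Uniqueness and non-existence theorems for conformally invariant equations}, J. Funct. Anal. 222 (2005).

\end{thebibliography}

\end{document}
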